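\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bl}{\bar\lambda}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\subjclass[2020]{52C23 (Primary), 37A30, 42B10, 28A80, 60G42 (Secondary)}
\keywords{Pinwheel tiling, diffraction, singular continuous spectrum, self-similarity, random walk, overlap coincidence}

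\title{Diffraction of the pinwheel tiling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spectral type of the pinwheel tiling of Conway and Radin. All spectral measures of the translation action are carried by the circles whose radii lie in one set of packing dimension zero, and no circle of positive radius has positive mass. Consequently the diffraction measure is the sum of the central peak and a purely singular continuous measure: it has no absolutely continuous background and no Bragg rings. Both statements come from a quantitative coincidence theorem for the random walk formed by the linear parts of the subdivision.
\end{abstract}

\maketitle

\section{Introduction and the main results}

\subsection{Spectrum of the pinwheel tiling}

Identify $\R^2$ with $\C$ and put $\lambda=2-i$. Let $T$ be the triangle with vertices $-(3+i)/2$, $(1-i)/2$ and $(1+i)/2$. It has area $1$ and sides $1,2,\sqrt5$. The images of $T$ under the similarities
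\begin{equation}\label{eq:ifs}
\begin{gathered}
f_1(z)=\frac{\bar z-2}{\lambda},\qquad f_2(z)=\frac{\bar z-i}{\lambda},\qquad f_3(z)=\frac{z}{\lambda},\\
f_4(z)=\frac{-z-1}{\lambda},\qquad f_5(z)=\frac{i\bar z+1}{\lambda}
\end{gathered}
\end{equation}
tile $T$. Subdividing $n$ times and multiplying by $\lambda^n$ gives a patch of $5^n$ congruent copies of $T$, called a \textit{supertile of level $n$}. A \textit{pinwheel tiling} is a tiling of the plane in which every finite patch is congruent to a patch of a supertile \cite{Radin94}. The point of a tile corresponding to $0\in T$ is its \textit{control point}.

The space $X$ of pinwheel tilings carries a unique translation invariant probability measure $\P$, see \cite{Radin95,MPS}. Write $e(t)=e^{2\pi i t}$. The \textit{spectral measure} of $F\in L^2(X)$ is the measure $\sigma_F$ on $\R^2$ with
$$\int F(\cT-x)\overline{F(\cT)}\,d\P(\cT)=\int e(k\cdot x)\,d\sigma_F(k),\qquad x\in\R^2.$$
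The \textit{diffraction measure} $\widehat\gamma$ is the Fourier transform of the autocorrelation of the set of control points.

The tiles occur in infinitely many orientations, because $\theta=\arctan(1/2)$ is an irrational multiple of $\pi$. Radin \cite{Radin93,Radin95} showed that the orientations equidistribute and that the spectrum is rotationally symmetric. Moody, Postnikoff and Strungaru \cite{MPS} proved that $\widehat\gamma$ is rotation invariant, so that its only atom is $\delta_0$. These arguments give no information in the radial direction. Whether the rest of the spectrum is singular, absolutely continuous or mixed is a long-standing question in aperiodic order; see \cite{Miles,MPS,BFG,GD} and \cite[Section 6.6]{BG}. As far as we know, neither type had been excluded. The Lyapunov exponent criteria for singularity \cite{BGM,BS} use a finite matrix with one row for each translation class of tiles, and here there are infinitely many classes. Our first result answers the question.

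\begin{theorem}\label{thm:sing}
There is a Borel set $E\subset[0,\infty)$ of packing dimension zero such that
$$\sigma_F(\{k:|k|\notin E\})=0\qquad\text{for every }F\in L^2(X).$$
In particular, the pinwheel tiling has purely singular spectrum.
\end{theorem}

\subsection{Bragg rings}

The simplest rotation invariant singular measure is arc length on a circle. Such \textit{Bragg rings} make up the diffraction of a crystal powder. Baake, Frettl\"oh and Grimm \cite{BFG} observed that the control points lie in a union of rotated square lattices. Their computations of $\widehat\gamma$ show sharp rings resembling those of a powder of square lattices, which suggested that $\widehat\gamma$ gives positive mass to certain circles; see also \cite{GD}. We prove that it does not.

\begin{theorem}\label{thm:rings}
For every $F\in L^2(X)$ and every $r>0$ we have $\sigma_F(\{k:|k|=r\})=0$.
\end{theorem}

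Let $\omega_r$ be the uniform probability measure on the circle of radius $r$.

\begin{cor}\label{cor:diff}
The diffraction measure of the pinwheel tiling is
$$\widehat\gamma=\delta_0+\int_0^\infty\omega_r\,d\vartheta(r),$$
where $\vartheta\ne0$ has no atoms and is carried by a set of packing dimension zero.
\end{cor}

Indeed, by Dworkin's argument \cite{Dworkin}, $|\widehat\varphi|^2\,\widehat\gamma$ is a spectral measure for every $\varphi\in C_c(\R^2)$. Rotation invariance and the central peak are given by \cite{MPS}, and $\vartheta\neq0$ because the autocorrelation has an atom at the origin.

\subsection{Random walk of the linear parts}

Our starting point is the method of Li and Sahlsten \cite{LS} for the Fourier transform of a self-affine measure. They cut the measure into pieces at the scale of the frequency, keep track only of the random walk formed by the linear parts of the pieces, and exploit the non-arithmeticity of this walk through a renewal theorem. We cut a supertile in the same way. The linear part of a piece determines a square lattice, whose orientation performs a centred walk on $\theta\Z$. This walk is recurrent and it spreads out. Recurrence leads to Theorem \ref{thm:sing}, and spreading is what finally rules out rings.

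In place of the renewal theorems of \cite{LS} we need a statement about two such walks, run at the same point of two overlapping supertiles. Each return of their difference to zero is a chance for the two tiles to coincide, and Proposition \ref{prop:coin} says that this happens at a polynomial rate. Coincidences of overlapping tiles were introduced by Solomyak \cite{Solomyak}, following Dekking \cite{Dekking}, as a criterion for pure point spectrum when there are finitely many orientations. The description of the tiles by rotated lattices is that of \cite{BFG}.

\begin{remark}
Section \ref{sec:coinproof} uses the particular maps \eqref{eq:ifs}, and we make no claim about other tilings with infinitely many orientations. We also do not determine the shape of the peaks seen in \cite{BFG}.
\end{remark}

\section{Preliminaries on pinwheel geometry}

\subsection{Symbolic notations and the orientation walk}

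For a word $w\in\{1,\dots,5\}^j$ write $f_w=f_{w_1}\circ\dots\circ f_{w_j}$, and let $\cS_j$ be the set of triangles $f_w(T)$. We call them \textit{tiles of depth $j$}. Any triangle $S$ similar to $T$ equals $h_S(T)$ for a unique similarity $h_S$. Its \textit{children} are the triangles $h_Sf_l(T)$, and its \textit{lattice} is $\Lambda(S)=h_S(\Z[i])$. Its \textit{chirality} $\chi(S)$ is $+1$ if $h_S$ preserves orientation and $-1$ otherwise. The third and fourth children have the chirality of their parent, and the other three have the opposite one.

\begin{definition}[Orientation index]
For $S\in\cS_j$ let $a(S)$ and $b(S)$ be the numbers of its ancestors of depths $0,\dots,j-1$ with chirality $+1$ and $-1$, respectively. Put
$$s(S)=a(S)-b(S),\qquad m(S)=s(S)+\tfrac56\chi(S).$$
\end{definition}

By induction, the linear part of $h_S$ is $z\mapsto\alpha z$ or $z\mapsto\alpha\bar z$, where $\alpha$ is a power of $i$ times $\lambda^{-a(S)}\bl^{-b(S)}$. Each $f_l^{-1}$ maps $\Z[i]$ into itself, so $0\in\Lambda(S)$. Hence
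\begin{equation}\label{eq:lattice}
\Lambda(S)=\lambda^{-a(S)}\bl^{-b(S)}\Z[i].
\end{equation}
Modulo $\pi/2$, the legs of $S$ have direction $s(S)\theta$ and the hypotenuse has direction $(s(S)\pm1)\theta$.

Let $S_j\in\cS_j$ be the tile containing a uniformly random point of $T$. The increment $m(S_{j+1})-m(S_j)$ is $\chi(S_j)$ with probability $2/5$ and $-\frac23\chi(S_j)$ with probability $3/5$. So $m(S_j)$ is a martingale with bounded increments of conditional variance $2/3$. By orthogonality of the increments and the martingale central limit theorem,
\begin{equation}\label{eq:clt}
\E\,s(S_j)^2=O(j),\qquad \sup_{t\in\R}\P\big(|s(S_j)-t|\le L_j\big)\to0\ \text{ if }L_j=o(\sqrt j).
\end{equation}

The only deep result we use is the following case of Baker's theorem \cite[Theorem 3.1]{Baker}. For non-zero algebraic numbers $\alpha,\beta$ there is $C$ such that
\begin{equation}\label{eq:baker}
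|\alpha\beta^n-1|\ge(2+|n|)^{-C}\qquad\text{for all }n\in\Z\text{ with }\alpha\beta^n\ne1.
\end{equation}
We apply it with $\beta=\bl/\lambda=e^{2i\theta}$, which is not a root of unity.

Throughout, $A\lesssim B$ means $A\le CB$ with an absolute constant, and a subscript indicates further dependence. We fix a radial Schwartz function $\rho\ge0$ on $\R^2$ with $\int\rho=1$ and $\widehat\rho$ supported in the unit disc, and we write $\rho_B(z)=B^2\rho(Bz)$.

\subsection{Local functions and their spectral measures}

Let $\widetilde X$ be the space of sequences $0\in S^0\subset S^1\subset\cdots$, where $S^n$ is congruent to $\lambda^nT$ and is a child of $S^{n+1}$. Write $S^n=U_n\lambda^n(T-z_n)$ with $U_n\in\mathrm O(2)$ and $z_n\in T$. There is a unique probability measure on $\widetilde X$ for which every pair $(U_n,z_n)$ is uniformly distributed. Almost surely the $S^n$ exhaust the plane, and translations and $\mathrm O(2)$ preserve the measure. Forgetting the supertiles is a factor map onto $(X,\P)$. It therefore suffices to prove both theorems for $\widetilde X$.

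A \textit{local function} is a function
$$F=\psi(U_{n_0})\Phi(z_{n_0}),$$
where $n_0\ge0$, $\Phi\in L^\infty(T)$, and $\psi$ is either $1$ or the determinant. Put $\psi(S)=1$ or $\psi(S)=\chi(S)$ accordingly. For $n\ge n_0$ we then have $F=\psi(U_n)u_n(z_n)$, where $u_{n_0}=\Phi$ and
\begin{equation}\label{eq:paste}
u_{n+J}=\psi(S)\,u_n\circ h_S^{-1}\quad\text{on each }S\in\cS_J.
\end{equation}
We extend $u_n$ by zero outside $T$. Note that $\|u_n\|_2=\|F\|_2$.

\begin{lemma}\label{lma:local}
There is a countable family of local functions of norm one with the following property. Let $A\subset(0,\infty)$ be a Borel set such that some spectral measure gives positive mass to $\{|k|\in A\}$. Then for every $\eps>0$ some $F$ in the family satisfies $\sigma_F(\{|k|\notin A\})\le\eps^2$.
\end{lemma}

\begin{proof}
The spectral subspace $H$ of $\{|k|\in A\}$ is non-zero and $\mathrm O(2)$-invariant. So it contains a non-zero vector on which $\mathrm{SO}(2)$ acts by a character. Applying the unitary spectral multiplier $(k/|k|)^l$, for a suitable $l\in\Z$, we get a non-zero $\mathrm{SO}(2)$-invariant vector of $H$. Its even or its odd part under reflection is a non-zero $F_0\in H$ on which $\mathrm O(2)$ acts by one of the two characters $\psi$.

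The conditional expectations of $F_0$ given $S^n$ converge to $F_0$. They have the form $\psi(U_n)\Phi(z_n)$ with $\Phi\in L^2(T)$. It remains to let $\Phi$ run through a countable set of bounded functions that is dense in the unit sphere of $L^2(T)$.
\end{proof}

For a local function $F$, let $\sigma$ be the image of $\sigma_F$ under $k\mapsto|k|$. Let $\sigma_n$ be the image of $|\widehat{u_n}(\xi)|^2d\xi$ under $\xi\mapsto5^{-n/2}|\xi|$. The next lemma says that these measures agree down to scale $5^{-n/2}$.

\begin{lemma}\label{lma:transfer}
Let $n\ge n_0$ and $W\ge1$. Let $A\subset[0,\infty)$ be Borel, and let $A^+$ be its open $W5^{-n/2}$-neighbourhood. Then
$$\sigma(A)\le\sigma_n(A^+)+O_F(W^{-1/4}),\qquad\sigma_n(A)\le\sigma(A^+)+O_F(W^{-1/4}).$$
\end{lemma}

\begin{proof}
Put $v_n(z)=u_n(\lambda^{-n}z)$. For fixed $x$, the probability that $x\notin S^n$ tends to zero. Hence the rotational average of the autocorrelation of $v_n$, divided by $5^n$, tends pointwise to the Fourier transform of $\sigma_F$. By L\'evy's continuity theorem, $\sigma_n\to\sigma$ weakly.

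Let $\delta=W^{-1/2}5^{n/2}$. Let $\varphi$ be the convolution of $\rho_\delta$ with the indicator of $\{k:\dist(|k|,A)\le\frac12W5^{-n/2}\}$. Then $\varphi$ is radial and continuous, with $0\le\varphi\le1$. It is within $O(W^{-1/2})$ of $1$ when $|k|\in A$, and of $0$ when $|k|\notin A^+$. The Fourier multiplier $\varphi(D)$ has norm at most one, commutes with isometries, and enlarges supports by at most $\delta$.

Let $v_n^\circ$ be $v_n$ with the $\delta$-neighbourhood of the boundary of $\lambda^nT$ removed, so that $5^{-n}\|v_n-v_n^\circ\|_2^2\lesssim_F W^{-1/2}$. For $N>n$, the function $v_N$ is a sum of $5^{N-n}$ signed isometric copies of $v_n$. Replace each by the corresponding copy of $v_n^\circ$. The images of these copies under $\varphi(D)$ have disjoint supports up to null sets. Therefore
$$5^{-N}\|\varphi(D)v_N\|_2^2=5^{-n}\|\varphi(D)v_n\|_2^2+O_F(W^{-1/4}).$$
Letting $N\to\infty$ gives $\int\varphi^2\,d\sigma=\int\varphi^2\,d\sigma_n+O_F(W^{-1/4})$, and both inequalities follow.
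\end{proof}

\section{Quantitative coincidence theorem for overlapping supertiles}\label{sec:coin}

For $K\ge0$ consider the group
$$G_K=\{z\mapsto i^lz+v:\ l\in\Z,\ v\in5^{-K}\Z[i]\}.$$
For $\gamma\in G_K$, the triangle $\gamma T$ has its own subdivisions $\gamma\cS_J$. A tile is called \textit{common} if it belongs to $\cS_J\cap\gamma\cS_J$ for some $J$.

\begin{prop}[Coincidence theorem]\label{prop:coin}
There is $\kappa\in(0,1/2)$ such that the following holds for all $J\ge1$, $0\le K\le J^\kappa$ and $\gamma\in G_K$. The common tiles of depth $J$ cover $T\cap\gamma T$ up to a set of area $O(J^{-\kappa})$.
\end{prop}

We prove this in Section \ref{sec:coinproof}. It is used through the following consequence. Let $V_K$ be the space of $G_K$-invariant functions in $L^2_{\mathrm{loc}}(\C)$. For a local function $F$ put
$$d(n,K)=\inf_{g\in V_K}\|u_n-g\|_{L^2(T)}.$$
This quantity is non-decreasing in $K$. The infimum is attained. By truncation, it is attained at some $g$ with $|g|\le\|\Phi\|_\infty$.

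\begin{cor}\label{cor:per}
If $K\le n^{\kappa/2}$, then $d(n,K)^2\lesssim_F n^{-\kappa}$.
\end{cor}

\begin{proof}
We may assume that $n$ is large and $K=\lfloor n^{\kappa/2}\rfloor$. Let $g(z)$ be the average of $u_n(\gamma z)$ over those $\gamma\in G_K$ with $\gamma z\in T$. Then $g\in V_K$, and each average has $\gtrsim25^K$ terms. So
$$\|u_n-g\|^2_{L^2(T)}\lesssim25^{-K}\sum_{\gamma\in G_K}\int_{T\cap\gamma^{-1}T}|u_n(z)-u_n(\gamma z)|^2\,dz.$$
Only $O(25^K)$ terms are non-zero. By \eqref{eq:paste}, the integrand vanishes on the tiles in $\cS_{n-n_0}\cap\gamma^{-1}\cS_{n-n_0}$. Now apply Proposition \ref{prop:coin}.
\end{proof}

We also record that, by \eqref{eq:lattice}, every $S\in\cS_J$ satisfies
\begin{equation}\label{eq:conj}
h_SG_Kh_S^{-1}=\{z\mapsto i^lz+v:\ l\in\Z,\ v\in5^{-K}\Lambda(S)\}.
\end{equation}

\section{Proof of the main results}

\subsection{Strategy of the proof}

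Corollary \ref{cor:per} says that $u_N$ is nearly periodic inside each tile of depth $J$, with a lattice of periods that depends only on the linear part of the tile. There are $5^J$ tiles but only $J+1$ lattices. So at every scale the Fourier transform of $u_N$ lives near a sparse set, and this gives Theorem \ref{thm:sing}.

If the Fourier transform also lives near one circle, then the fourfold symmetry in $G_K$ forces the periodic patterns of different tiles to agree. Periodicity then spreads to much larger scales, until $u_N$ is close to a short sum of plane waves. This contradicts the spreading \eqref{eq:clt} of the orientation walk, which gives Theorem \ref{thm:rings}.

\subsection{Reduction to the linear parts}

Fix a local function $F$. Given $n$ and $K$, choose $g\in V_K$ attaining $d(n,K)$ with $|g|\le\|\Phi\|_\infty$. For $S\in\cS_J$ put $g_S=\psi(S)\,g\circ h_S^{-1}$. By \eqref{eq:conj}, $g_S$ is invariant under $z\mapsto iz$ and under translation by $5^{-K}\Lambda(S)$.

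\begin{lemma}\label{lma:twoscale}
Let $\cS\subset\cS_J$, and let $\beta$ be the total area of the tiles in $\cS_J\setminus\cS$. For $B>0$ put
$$w=\sum_{S\in\cS}(\one_S*\rho_B)\,g_S.$$
Then
$$\|u_{n+J}-w\|_2\le d(n,K)+O_F\big(\beta^{1/2}+(5^{J/2}/B)^{1/2}\big).$$
Moreover, $\widehat w$ is supported within distance $B$ of the union of the lattices $5^K\bl^{a(S)}\lambda^{b(S)}\Z[i]$, $S\in\cS$.
\end{lemma}

\begin{proof}
By \eqref{eq:paste}, the function $\sum_{S\in\cS}\one_Sg_S$ is within $d(n,K)+O_F(\beta^{1/2})$ of $u_{n+J}$. Its difference from $w$ is pointwise at most $\|\Phi\|_\infty\sum_S|\one_S-\one_S*\rho_B|$. This last sum is bounded by $2$. Its integral is $O(5^{J/2}/B)$, because the total perimeter of the tiles is $O(5^{J/2})$. For the last claim, note that the lattices listed are the duals of the lattices $5^{-K}\Lambda(S)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sing}}

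Fix a local function $F$; constants in this proof may depend on it. For large $N$ put
$$K=\lfloor N^{\kappa/4}\rfloor,\qquad t_0=\lfloor(N-\sqrt N)/K\rfloor,\qquad R_t=5^{tK/2}.$$
For $0\le t\le t_0$ apply Lemma \ref{lma:twoscale} with $J=tK$, $n=N-J\ge\sqrt N$, $\cS=\cS_J$ and $B=R_{t+1}$. At most $N+1$ lattices occur, each of mesh $R_{t+2}$. Let $\Omega_t$ be the closed $R_{t+1}$-neighbourhood of their union. Corollary \ref{cor:per} gives
$$\int_{\C\setminus\Omega_t}|\widehat{u_N}|^2\lesssim N^{-\kappa/2}.$$
Let $Z_N$ be the set of $\xi$ with $|\xi|\le N5^{N/2}$ that lie outside at most $N^{-\kappa/4}(t_0+1)$ of the sets $\Omega_t$. Put $A_N=\{5^{-N/2}|\xi|:\xi\in Z_N\}$. By Markov's inequality,
\begin{equation}\label{eq:AN}
\sigma_N([0,N]\setminus A_N)\lesssim N^{-\kappa/4}.
\end{equation}

We now cover $Z_N$. Fix the set of exceptional indices $t$, for which there are at most $2^{t_0+1}$ choices. Start with $5^{O(\sqrt N)}$ discs of radius $R_{t_0+2}$ covering $\{|\xi|\le N5^{N/2}\}$, and refine them for $t=t_0,\dots,0$. A disc of radius $R_{t+2}$ is covered by $O(5^K)$ discs of radius $R_{t+1}$, while its intersection with $\Omega_t$ is covered by $O(N)$ such discs. Thus $Z_N$ is covered by
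$$2^{t_0+1}\,5^{O(\sqrt N)}\,(CN)^{t_0+1}\,(C5^K)^{N^{-\kappa/4}(t_0+1)}=5^{o(N)}$$
discs of radius $5^{K/2}$.

It follows that the $N5^{-N/2}$-neighbourhood $A_N^+$ of $A_N$ is covered by $5^{o(N)}$ intervals of length $5^{-N/3}$. By \eqref{eq:AN} and Lemma \ref{lma:transfer} with $W=N$,
$$\sigma([0,N-1]\setminus A_N^+)\lesssim N^{-\kappa/4}.$$
By the Borel--Cantelli lemma, $\sigma$ is carried by
$$E_F=\bigcup_{l_0}\ \bigcap_{l\ge l_0}A^+_{2^l}.$$
Each intersection has upper box dimension zero: at scale $\delta$, use the cover with $N=2^l$ and $5^{-N/3}\le\delta<5^{-N/6}$. So $E_F$ has packing dimension zero.

Let $E$ be the union of $\{0\}$ and the sets $E_F$, where $F$ runs over the family in Lemma \ref{lma:local}. Applying that lemma to $A=(0,\infty)\setminus E$ shows that no spectral measure gives positive mass to $\{|k|\in A\}$. \qed

\subsection{A ring propagates periodicity}

Suppose that some spectral measure gives positive mass to the circle of radius $r>0$. Let $\eps\in(0,1)$. By Lemmas \ref{lma:local} and \ref{lma:transfer}, there are a local function $F$ of norm one and a number $W\ge1$ such that
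\begin{equation}\label{eq:ring}
\int_{||\xi|-r5^{n/2}|>W}|\widehat{u_n}(\xi)|^2\,d\xi\le2\eps^2\qquad\text{for all }n\ge n_0.
\end{equation}
Below, ``large'' may depend on $r,\eps,F$ and $W$, but constants without a subscript do not.

\begin{lemma}\label{lma:step}
There is $j_0=j_0(W,\eps)$ with the following property. Let $n$ and $J$ be large, let $K\ge2J^{2/3}$, and put $N=n+J-j_0$. Then there is a trigonometric polynomial $p\in V_{\lfloor J/2\rfloor}$ with
$$\|u_N-p\|_{L^2(T)}\lesssim d(n,K)+\eps,$$
all of whose frequencies $\xi$ satisfy $\big||\xi|-r5^{N/2}\big|\le3W$.
\end{lemma}

\begin{proof}
Write $\eta=d(n,K)+\eps\le2$, $R=r5^{(n+J)/2}$ and $K'=\lceil J/2+J^{2/3}\rceil$.

\textbf{Step 1: a common lattice.} Let $\cS$ consist of the tiles $S\in\cS_J$ with $|s(S)|\le J^{2/3}$. By \eqref{eq:clt}, the remaining tiles have area $o(1)$ as $J\to\infty$. For $S\in\cS$ we have $\min(a(S),b(S))\ge K'-K$, so $g_S\in V_{K'}$.

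Apply Lemma \ref{lma:twoscale} with $B=B_05^{J/2}$. Here $B_0\ge2W$ depends only on $F,\eps,W$, and is so large that $\|u_{n+J}-w\|_2\lesssim\eta$. Expanding each $g_S$ in a Fourier series, we get
$$w(z)=\sum_{k\in5^{K'}\Z[i]}\varphi_k(z)\,e(k\cdot z),$$
where $\varphi_{ik}=\varphi_k$ and $\widehat{\varphi_k}$ is supported in $\{|\zeta|\le B\}$. Since $2B<5^{K'}$ for large $J$, the terms have disjoint Fourier supports.

\textbf{Step 2: the envelopes vary slowly.} Let $\mathcal A=\{\xi:||\xi|-R|\le W\}$. Suppose that $|\zeta|\le B$ and that all four points $i^lk+\zeta$ lie in $\mathcal A$. The identity $|k+\zeta|^2-|-k+\zeta|^2=4k\cdot\zeta$ gives $|k\cdot\zeta|\le RW$. In the same way $|ik\cdot\zeta|\le RW$. For large $n$ we also have $|k|\ge R-W-B\ge R/\sqrt2$. Hence
\begin{equation}\label{eq:kept}
|\zeta|\le2W\qquad\text{and}\qquad\big||k|-R\big|\le3W.
\end{equation}

Define $\varphi_k'$ by keeping $\widehat{\varphi_k}(\zeta)$ when \eqref{eq:kept} holds and replacing it by zero otherwise. Put
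$$H(y,z)=\sum_k\varphi'_k(y)e(k\cdot z),\qquad w'(z)=H(z,z).$$
The sum is finite, and $H(y,\cdot)\in V_{K'}$ for each $y$. For every discarded pair $(k,\zeta)$ with $|\zeta|\le B$, one of the points $i^lk+\zeta$ lies outside $\mathcal A$. At that point $\widehat w$ takes the value $\widehat{\varphi_k}(\zeta)$. So by \eqref{eq:ring},
$$\|w-w'\|_2^2\le4\int_{\C\setminus\mathcal A}|\widehat w|^2\lesssim\eta^2.$$
In particular $\|w'\|_2\lesssim1$. Plancherel's theorem and the disjointness of the Fourier supports give
\begin{equation}\label{eq:slow}
\int_\C|H(z+t,z)-H(z,z)|^2\,dz\lesssim W^2|t|^2,\qquad t\in\C.
\end{equation}

\textbf{Step 3: freezing the envelopes.} For $S\in\cS_{j_0}$ let $H_S(z)$ be the average of $H(y,z)$ over $y\in S$. For $z\in S$ we have
$$|H_S(z)-w'(z)|^2\le5^{j_0}\int_{|t|\le\diam S}|H(z+t,z)-H(z,z)|^2\,dt.$$
So \eqref{eq:slow} gives $\sum_S\|H_S-w'\|^2_{L^2(S)}\lesssim W^25^{-j_0}$. Choose $j_0$ with $W^25^{-j_0}\le\eps^2$. Then some $S\in\cS_{j_0}$ satisfies
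$$5^{j_0}\|u_{n+J}-H_S\|^2_{L^2(S)}\lesssim\eta^2.$$
Take $p=\psi(S)H_S\circ h_S$. By \eqref{eq:paste}, $\|u_N-p\|_{L^2(T)}\lesssim\eta$. By \eqref{eq:conj}, $p\in V_{K'-j_0}\subset V_{\lfloor J/2\rfloor}$. The condition on the frequencies follows from \eqref{eq:kept}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:rings}}

We keep the assumptions of the previous subsection and derive a contradiction.

\textbf{Step 1: iteration.} Consider the statement that $d(N,\lfloor N^\alpha\rfloor)\lesssim\eps$ for all large $N$. It holds for $\alpha=\kappa/2$ by Corollary \ref{cor:per}. If it holds for $\alpha$, then it holds for $\alpha'=\min(1.4\alpha,0.9)$. To see this, apply Lemma \ref{lma:step} with
$$J=2\lceil N^{\alpha'}\rceil,\qquad n=N-J+j_0,\qquad K=\lfloor n^\alpha\rfloor.$$
After a number of steps depending only on $\kappa$, we reach $\alpha=0.9$. Apply the lemma once more, with $n=\lfloor N^{0.9}\rfloor$, $K=\lfloor n^{0.9}\rfloor$ and $J=N-n+j_0$.

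All the constants lost so far are absolute. So we can fix $\eps$ small enough that, for every large $N$, there is a trigonometric polynomial $p_N$ with
\begin{equation}\label{eq:pN}
\|u_N-p_N\|_{L^2(T)}\le1/10,
\end{equation}
whose frequencies lie in $5^{\lceil0.45N\rceil}\Z[i]$ and within $3W$ of the circle of radius $r5^{N/2}$. From now on constants may depend on $r$ and $W$.

\textbf{Step 2: the frequencies lie on the circle.} By \eqref{eq:pN}, $p_N\ne0$. If $\xi$ is one of its frequencies, then
$$5^{-N}|\xi|^2\in5^{-\lceil N/10\rceil}\Z,\qquad5^{-N}|\xi|^2=r^2+O(5^{-N/2}).$$
For large $N$ these conditions determine $5^{-N}|\xi|^2$, and the values for $N$ and $N+1$ must agree. Hence the value is $r^2$.

Write $r^2=5^\nu q$, where $\nu\in\Z$ and $q$ is an integer prime to $5$. Let $\Xi_N$ be the set of Gaussian integers of norm $r^25^N$. We have shown that it contains all frequencies of $p_N$. Each $\xi\in\Xi_N$ is uniquely of the form $\xi=\xi_0\lambda^a\bl^b$, with $\xi_0\in\Z[i]$, $|\xi_0|^2=q$ and $a+b=N+\nu$. Put $\iota(\xi)=b-a$. There are finitely many $\xi_0$, so $\#\Xi_N=O(N)$. By \eqref{eq:baker},
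\begin{equation}\label{eq:sep}
|\xi-\xi'|\gtrsim N^{-C}5^{N/2}\qquad\text{for distinct }\xi,\xi'\in\Xi_N.
\end{equation}

\textbf{Step 3: the orientations spread.} Let $j=\lfloor N^{1/4}\rfloor$. For $S\in\cS_{N-j}$ put $p_S=\psi(S)\,p_j\circ h_S^{-1}$. Both $p_N$ and $\sum_S\one_Sp_S$ are within $1/10$ of the unit vector $u_N$ in $L^2(T)$. Therefore
\begin{equation}\label{eq:corr}
\Big|\sum_{S\in\cS_{N-j}}\int_Sp_N\,\overline{p_S}\Big|\ge\frac12.
\end{equation}

The frequencies of $p_S$ are those of $p_j$, possibly conjugated, multiplied by a unit and by $\bl^{a(S)}\lambda^{b(S)}$. So they lie in $\Xi_N$ and satisfy $|\iota(\xi)-s(S)|\le j+|\nu|$.

The average of $e(\zeta\cdot z)$ over $S$ is $O(1/(|\zeta|\diam S))$. Hence, by \eqref{eq:sep}, the Gram matrix of the exponentials with frequencies in $\Xi_N$, for normalised area on $S$, is $I+O(N^{C+1}5^{-j/2})=I+o(1)$ in operator norm. The same holds on $T$. In particular the coefficients $c_\xi$ of $p_N$ have $\ell^2$ norm at most $2$, and so do those of $p_S$. It follows that
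$$\frac1{|S|}\Big|\int_Sp_N\,\overline{p_S}\Big|\le2\Big(\sum_{\xi:\,|\iota(\xi)-s(S)|\le j+|\nu|}|c_\xi|^2\Big)^{1/2}+o(1).$$
Average over $S$ and use the Cauchy--Schwarz inequality. The left side of \eqref{eq:corr} is then at most
$$4\sup_t\P\big(|s(S_{N-j})-t|\le j+|\nu|\big)^{1/2}+o(1).$$
This tends to zero by \eqref{eq:clt}, a contradiction. \qed

\section{Proof of the coincidence theorem}\label{sec:coinproof}

Fix $\gamma\in G_K$. All constants in this section are independent of $K$ and $\gamma$. For a tile $\gamma S$ of the second subdivision put $s(\gamma S)=s(S)$ and $m(\gamma S)=m(S)$. Its legs still have direction $s(\gamma S)\theta$ modulo $\pi/2$. For $S\in\cS_j$ and $S'\in\gamma\cS_j$, the \textit{relative index}
$$D(S,S')=s(S)-s(S')$$
is an even integer.

\subsection{A martingale for the relative orientation}

The two subdivisions define different filtrations. We first replace $D$ by a martingale for the first one.

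\begin{lemma}\label{lma:mart}
There are an integer $C_1\ge1$ and a function $M$ on the tiles $S\in\bigcup_j\cS_j$ contained in $\gamma T$, with the following properties.
\begin{itemize}
\item[(1)] $M(S)$ is the average of $M$ over the children of $S$.
\item[(2)] $|M(S)-D(S,S')|\le C_1$ whenever $S'\in\gamma\cS_j$ meets $S\in\cS_j$.
\item[(3)] The values of $M$ on a tile and on a child differ by at most $2C_1+2$.
\end{itemize}
\end{lemma}

\begin{proof}
If two tiles of $\gamma\cS_j$ share a segment, then they have parallel sides. As $\theta/\pi$ is irrational, their indices differ by at most $2$. A small convex neighbourhood of $S$ in $\gamma T$ meets boundedly many tiles of $\gamma\cS_j$. Any two of these are joined by a chain of such tiles in which consecutive ones share a segment. So $s(S')$ varies by $O(1)$ over the tiles $S'$ meeting $S$.

Let $m'_k(z)$ be the value of $m$ on the tile of $\gamma\cS_k$ containing $z$. The function $m'_{k+1}-m'_k$ is bounded and has mean zero on each tile of $\gamma\cS_k$. Only tiles meeting $\partial S$ contribute to its integral over $S$. So for $k\ge j$ its average over $S$ is $O(5^{-(k-j)/2})$. We may therefore define
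$$M(S)=m(S)-\lim_{k\to\infty}\frac1{|S|}\int_Sm'_k,$$
and the limit is within $O(1)$ of the average of $m'_j$ over $S$. This gives (2). Property (1) holds for both terms separately. Property (3) follows from (2), since $D$ changes by at most $2$ when both tiles are replaced by children.
\end{proof}

\subsection{Steering the relative orientation}

Let $\cC$ be the attractor of $\{f_3,f_4\}$, and call $\cC(S)=h_S(\cC)$ the \textit{core} of $S$. Along the core the chirality never changes.

The disc with centre $-(2+i)/10$ and radius $0.26$ is mapped into itself by $f_3$ and $f_4$. Its images have centres $-(3+4i)/50$ and $-(17+6i)/50$, and radius less than $0.117$. They are disjoint, and they lie in the interior of $T$ and in the open square $Q=(-\frac12,\frac12)^2$. Hence
\begin{equation}\label{eq:core}
\cC\subset Q\cap\operatorname{int}T,\qquad\delta_0:=\dist(f_3\cC,f_4\cC)>0.
\end{equation}
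The sets $f_w\cC$ with $w\in\{3,4\}^k$ are the \textit{pieces of generation $k$}. The next lemma is a stable version of the familiar rigidity of self-embeddings of a separated self-similar set; compare \cite{EKM}.

\begin{lemma}\label{lma:rigid}
Let $\varphi(z)=\alpha z+\beta$ with $|\alpha|=5^{-k_0/2}$. If $\varphi(\cC)$ lies in the $\eps$-neighbourhood of $\cC$, then $\alpha=\pm\lambda^{-k_0}+O(\eps)$.
\end{lemma}

\begin{proof}
By induction on $k$, any two points of $\cC$ are joined by a chain in $\cC$ with steps at most $\max(\delta_0,5^{-k/2}\diam\cC)$. So they are joined by a chain with steps at most $\delta_0$.

Let $k_1$ be the largest integer with $5^{-k_1/2}\delta_0\ge10\eps$. We may assume $k_1>k_0$, as the claim is trivial otherwise. Let $k_0\le k\le k_1$, and let $P$ be a piece of generation $k-k_0$. Points of $\varphi(P)$ are joined by chains with steps at most $5^{-k/2}\delta_0$. Distinct pieces of generation $k$ are at distance at least $5^{-(k-1)/2}\delta_0$. So $\varphi(P)$ lies in the $\eps$-neighbourhood of a single piece $P^*$ of generation $k$.

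The map $P\mapsto P^*$ respects inclusions. Two sibling pieces have different images, because $5^{-(k-1)/2}\diam\cC>5^{-k/2}\diam\cC+2\eps$. So $P\mapsto P^*$ is an isomorphism onto the binary tree of pieces below $\cC^*$, down to generation $k_1$.

Give each piece its natural equal-weight measure. At generation $k_1$ the barycentres of $\varphi(P)$ and $P^*$ differ by $O(\eps)$. By averaging, the same holds for $P=f_3\cC$ and $P=f_4\cC$. Let $c\ne0$ be the difference of the barycentres of these two pieces. The corresponding difference for the children of $\cC^*$ is $\pm\lambda^{-k_0}c$. Thus $\alpha c=\pm\lambda^{-k_0}c+O(\eps)$.
\end{proof}

Call $S\in\cS_j$ and $S'\in\gamma\cS_j$ \textit{linked} if $S'$ meets $\cC(S)$. Every tile $S\subset\gamma T$ is linked to some $S'$.

\begin{lemma}\label{lma:steer}
Let $(S,S')$ be linked, with $D=D(S,S')\ne0$. Then there is a linked pair $(S_1,S_1')$ of descendants, at most $O(\log|D|)$ generations below, with
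$$\chi(S_1)=\chi(S),\qquad D(S_1,S'_1)=D+2\chi(S).$$
\end{lemma}

\begin{proof}
Let $\ell=\lceil C_2\log|D|\rceil$, where $C_2$ is a large constant. For $z\in\cC(S)\cap S'$, follow the descendants of $S$ whose cores contain $z$, together with a nested sequence of descendants of $S'$ containing $z$. These pairs are linked. The relative index stays equal to $D$ while the two chiralities agree. It changes by $2\chi(S)$ right after they first disagree. So we are done if they disagree within $\ell$ generations for some choice of $z$ and of the sequence.

Suppose that they never do. Then $\chi(S')=\chi(S)$, and every $z\in\cC(S)\cap S'$ lies in $h_{S'}f_w(T)$ for some $w\in\{3,4\}^\ell$. In the coordinates given by $h_{S'}^{-1}$, every such $z$ is within $\eps=5^{(1-\ell)/2}$ of $\cC$. By \eqref{eq:core}, it is then at distance $\gtrsim1$ from $\partial T$. So, for an absolute constant $k_0$, some piece of $\cC(S)$ of generation $k_0$ is contained in $S'$.

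Thus there is $w\in\{3,4\}^{k_0}$ such that $\varphi=h_{S'}^{-1}h_Sf_w$ maps $\cC$ into the $\eps$-neighbourhood of $\cC$. The linear part of $\varphi$ is $\lambda^{-k_0}(\bl/\lambda)^{\pm D/2}$ times a power of $i$. Lemma \ref{lma:rigid} gives
$$|i^l(\bl/\lambda)^{D/2}-1|\lesssim5^{-\ell/2}$$
for some $l$. For large $C_2$ this contradicts \eqref{eq:baker}.
\end{proof}

\subsection{Overlaps on a common lattice}

\begin{lemma}\label{lma:table}
Let $(S,S')$ be linked, with $\Lambda(S)=\Lambda(S')$. Then $S$ and $S'$ have a common descendant at most $O(1)$ generations below.
\end{lemma}

\begin{proof}
The isometry $\phi=h_S^{-1}h_{S'}$ preserves $\Z[i]$, and $\phi T$ meets $\cC$. Since $T\subset\overline Q\cup(\overline Q-1)$, it follows from \eqref{eq:core} that $\phi(0)=0$ or $\phi(-1)=0$. The case $\phi(z)=-z-1$ is impossible, because then $\phi T$ misses the interior of $T$.

Exchanging the two tiles if necessary, we may assume that $\phi(0)\in\{0,-1\}$. Apart from the identity, this leaves the fourteen isometries in the first column below.
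$$
\begin{array}{r|l|l|r}
\phi(z)&w&w'&f_w^{-1}\phi f_{w'}(z)\\ \hline
z-1&1&2&z\\
iz&5&2&z\\
-iz&2&5&z\\
-iz-1&1&5&z\\
-z&4&3&z-1\\
\bar z&53&51&-z\\
-\bar z&23&21&-z\\
-i\bar z&51&23&-z\\
-\bar z-1&13&21&-z\\
i\bar z&52&52&-i\bar z\\
\bar z-1&12&52&-i\bar z\\
-i\bar z-1&12&22&-i\bar z\\
iz-1&1&4&i\bar z\\
i\bar z-1&142&424&-iz
\end{array}
$$
In each row, $f_wT$ and $\phi f_{w'}T$ are descendants of $T$ and $\phi T$ of the same generation. The last column gives their relative position. It is either the identity or the first entry of an earlier row, which proves the lemma.

The rows with words of length one are read off from \eqref{eq:ifs}. The rows with words of length two follow from
\begin{align*}
5f_{12}&=z-4-i,&5f_{13}&=\bar z-4-2i,&5f_{21}&=z-1-2i,\\
5f_{22}&=z+1-i,&5f_{23}&=\bar z+1-2i,&5f_{51}&=iz+2-i,\\
5f_{52}&=iz+1+i,&5f_{53}&=i\bar z+2+i.
\end{align*}
For the last row,
$$f_{142}(z)=-\frac{z}{5\bl}-\frac{26+12i}{25},\qquad\phi f_{424}(z)=\frac{iz}{5\bl}-\frac{26+12i}{25}.\qedhere$$
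\end{proof}

Call $S\in\cS_j$ \textit{admissible} if $S\subset\gamma T$ and $\min(a(S),b(S))\ge K$. Descendants of admissible tiles are admissible. If $S$ is admissible, then $\Lambda(S)\supset5^{-K}\Z[i]$, so $\gamma\Lambda(S)=\Lambda(S)$. By \eqref{eq:lattice}, $D(S,S')=0$ then implies $\Lambda(S')=\Lambda(S)$.

\begin{lemma}\label{lma:moves}
Put $L=3C_1+3$, and let $S$ be admissible.
\begin{itemize}
\item[(1)] If $|M(S)|\le L$, then $S$ has a descendant which is a common tile, at most $O(1)$ generations below.
\item[(2)] If $|M(S)|>L$, then $S$ has a descendant $S_1$ with $|M(S_1)-M(S)|\ge1$, at most $O(\log|M(S)|)$ generations below.
\end{itemize}
\end{lemma}

\begin{proof}
(1) Pass to a child of chirality $+1$ and link it to a tile of the second subdivision. By Lemma \ref{lma:mart}, the relative index $D$ is bounded. If $D\le0$, use Lemma \ref{lma:steer} repeatedly until $D=0$.

If $D>0$, use that lemma until $D\ge4C_1+3$. Then pass to a child of chirality $-1$ and link it afresh. By Lemma \ref{lma:mart} its relative index is still positive, and Lemma \ref{lma:steer} now brings it down to zero. In both cases Lemma \ref{lma:table} finishes the proof.

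(2) Link $S$ to some $S'$, so that $|D(S,S')|>2C_1+3$. We can apply Lemma \ref{lma:steer} $C_1+1$ times without reaching $D=0$. This changes $D$ by $2C_1+2$, and hence changes $M$ by at least $2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:coin}}

Let $S_0$ be admissible, and let $S_{j+1}$ be a uniformly random child of $S_j$. Then $M_j=M(S_j)$ is a martingale with increments less than $L$. Let $\tau$ be the first $j$ for which $S_j$ is common. For a large number $\Delta$, put
$$\tau'=\min\big(\tau,\ \inf\{j:|M_j|\ge\Delta\}\big).$$
We claim that, for an absolute constant $C_3\ge2$,
\begin{equation}\label{eq:two}
\P(\tau'<\tau)\lesssim\frac{|M_0|+1}{\Delta},\qquad\E\,\tau'\lesssim\Delta^{C_3}.
\end{equation}
Both bounds are trivial if $|M_0|\ge\Delta$, so assume $|M_0|<\Delta$.

By Lemma \ref{lma:moves}(1), there is a constant $k$ such that, whenever $|M_j|\le L$, the conditional probability of $\tau\le j+k$ is at least $5^{-k}$. So the expected number of times $j<\tau$ with $|M_j|\le L$ is at most $k5^k$. At each such time $|M_j|$ increases by at most $L$. At all other times $M_j$ cannot change sign, so $|M_j|$ has conditional drift zero. Therefore
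$$\E|M_{\tau'\wedge j}|\le|M_0|+Lk5^k\qquad\text{for all }j.$$
Markov's inequality gives the first bound in \eqref{eq:two}.

For the second bound, let $\ell=O(\log\Delta)$ exceed the number of generations in both parts of Lemma \ref{lma:moves} for all tiles with $|M|<\Delta$. Suppose that $\tau'>t\ell$. With conditional probability at least $5^{-\ell}$, the walk passes through the descendant of $S_{t\ell}$ given by that lemma. In that case either $\tau'\le(t+1)\ell$, or the stopped martingale moves by at least $1$ within the next $\ell$ steps. Kolmogorov's maximal inequality gives
$$5^{-\ell}\,\P(\tau'>t\ell)\le\P\big(t\ell<\tau'\le(t+1)\ell\big)+\E\big(M_{\tau'\wedge(t+1)\ell}-M_{\tau'\wedge t\ell}\big)^2.$$
The sum of the right side over $t\ge0$ is $O(\Delta^2)$. Hence $\E\,\tau'\lesssim\ell\,5^\ell\Delta^2$, and \eqref{eq:two} is proved.

Put $\kappa=1/(2C_3+2)$ and $\Delta=J^{2\kappa}$. For large $J$, \eqref{eq:two} gives
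\begin{equation}\label{eq:tail}
\P(\tau>J/2)\le\P(\tau'<\tau)+\P(\tau'>J/2)\lesssim(|M_0|+1)J^{-2\kappa}.
\end{equation}

In Proposition \ref{prop:coin} we may assume that $J$ is large. Since the groups $G_K$ increase, we may also assume that $K=\lfloor J^\kappa\rfloor$. Consider the tiles of depth $3K\le J/2$ that meet $\gamma T$. Those not contained in $\gamma T$ have total area $O(5^{-3K/2})$. Those with $\min(a,b)<K$ have $|s|>K$, so by \eqref{eq:clt} their total area is $O(1/K)$.

Every remaining tile is admissible, and has $|M|=O(K)$ by Lemma \ref{lma:mart}(2). Descendants of common tiles are common. So by \eqref{eq:tail}, common tiles of depth $J$ cover all but a proportion $O(KJ^{-2\kappa})$ of each remaining tile. The three errors add up to $O(J^{-\kappa})$. \qed

\end{document}
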